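\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Qb{{\overline{\mathbb Q}}}
\def\M{{\mathcal M}}
\def\V{{\mathcal V}}
\def\Sp{{\mathcal S}}
\def\cO{{\mathcal O}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\Def{\operatorname{Def}}
\def\Pic{\operatorname{Pic}}
\def\de{\delta}
\def\e{\varepsilon}
\def\s{\sigma}
\def\ka{\kappa}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Universality of vanishing theta constants of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that arbitrary algebraic conditions can be expressed by the
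vanishing of theta constants of curves. Every scheme of finite type
over $\Qb$ is \'etale locally an intersection of theta-null divisors
in a moduli space of curves, and these curves can be chosen to cover
any given family over the scheme. In particular, a curve is defined
over a number field if and only if it is covered by a curve that is
made rigid by its vanishing theta constants. We prove the same
criterion with a single theta characteristic, and show that the loci
of theta characteristics with a given number of sections have all
singularity types.
\end{abstract}
\maketitle

\section{Notation and definitions}
All curves are complex, smooth, connected and projective, and $\Qb$
is a subfield of $\C$. For a $g\times g$ period matrix $\tau$ and a
{\it characteristic} $m=[\e,\de]$, where $\e,\de\in\{0,1\}^g$, we put
$$
\theta_m(\tau,z):=\sum_{n\in\Z^g+\e/2}
\exp\pi i\left(n^t\tau n+2n^t(z+\de/2)\right).
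$$
This function has the parity of $\e\cdot\de$ in $z$, and the values
$\theta_m(\tau,0)$ for even $m$ are the {\it theta constants}. Two
classical facts, valid for every $\tau$, will be used (see
\cite{igusa} and \cite[\S1]{gsm}):
\begin{itemize}
\item[(T1)] the $4^g$ functions $\theta_m(\tau,2z)$ are a basis of
sections of a line bundle algebraically equivalent to $4\Theta$;
\item[(T2)] the gradients at $z=0$ of the odd theta functions span
$\C^g$.
\end{itemize}

Let $\M_g^{4,8}$, for $g\ge3$, be the moduli space of curves with a
level $(4,8)$ structure. It is smooth, is defined over $\Qb$, and
carries a universal curve. On it each characteristic $m$ labels a
{\it theta characteristic} $\ka_m$, that is, a square root of the
canonical bundle. By Riemann's theorem $h^0(\ka_m)$ is the order of
vanishing of $\theta_m$ at $z=0$. For even $m$ the divisor of
$\theta_m(\tau,0)$ on $\M_g^{4,8}$ is twice a divisor $\cD_m$, the
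{\it theta-null divisor}. For a set $\Sigma$ of even characteristics
we consider the scheme-theoretic intersection
$$
\V_g(\Sigma):=\bigcap_{m\in\Sigma}\cD_m\subset\M_g^{4,8}.
$$
We also consider the locus $\Sp_g^r$ of pairs $(C,\ka)$ such that
$h^0(\ka)\ge r+1$ and $h^0(\ka)\equiv r+1$ mod $2$. It is a closed
substack of the moduli stack of curves with a theta characteristic,
with the structure introduced by Harris \cite{harris} and recalled in
section 2. For even $r\ge2$ these loci stratify the set where the
gradient of an odd theta function vanishes, so that the corresponding
theta-hyperplane of \cite{cs} is undefined. Both $\V_g(\Sigma)$ and
$\Sp_g^r$ are defined over $\Qb$.

It is an old problem to understand which theta constants can vanish
together, and what their vanishing means. In \cite[\S4]{gsm}
Grushevsky and Salvati Manni reduce the injectivity of their gradient
map to a question of this kind, and answer it in genus 3 and 4, where
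the possibilities can be listed. The classical answers for curves
involve simple geometry: the curve is hyperelliptic
\cite{tata}, \cite{poor}, \cite{schneider}, or has certain
automorphisms \cite{hfarkas}, \cite{accola}. For $\Sp_g^r$, Harris
bounded the codimension by $r(r+1)/2$, small $r$ were studied in
\cite{teixidor}, and components of the expected dimension were
constructed in \cite{gfarkas}, \cite{benzo}. Here we prove that once
the genus is allowed to grow, the only restriction on the local
geometry of $\V_g(\Sigma)$ is its field of definition.

\begin{thm}\label{main}
Let $Y$ be a scheme of finite type over $\Qb$, let $\cB\to Y$ be a
family of curves of genus at least two, and let $y\in Y(\Qb)$. Then
there exist an \'etale neighborhood $U\to Y$ of $y$, a genus $g$, a
set $\Sigma$ of even characteristics, and an \'etale morphism
$$
U\longrightarrow\V_g(\Sigma)
$$
such that the pullback to $U$ of the universal curve has a finite
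surjective $U$-morphism to $\cB\times_YU$.
\end{thm}

The scheme $Y$ need not be reduced, and no extra parameters are
added to it. Taking for $Y$ a point, we get a criterion in the style
of Belyi's theorem \cite{belyi}.

\begin{cor}\label{belyi}
A curve of genus at least two can be defined over a number field if
and only if it is covered by a curve that is an isolated point of
some $\V_g(\Sigma)$. The point can be chosen to be reduced.
\end{cor}

\begin{cor}\label{germs}
For every scheme $Y$ of finite type over $\Qb$ and every
$y\in Y(\C)$, the analytic germ $(Y,y)$ is isomorphic to a germ of
some $\V_g(\Sigma)$.
\end{cor}

We then obtain two results about a single theta characteristic.

\begin{thm}\label{single}
Let $\cB\to Y$ be as in theorem \ref{main}, with $Y$ integral. Then
for some $g$ and $r$ there is a non-empty scheme $U$, \'etale over
both $Y$ and $\Sp_g^r$, whose family of curves of genus $g$ covers
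$\cB\times_YU$. In particular every curve defined over a number field
is covered by a reduced isolated point of some $\Sp_g^r$.
\end{thm}

As in \cite{vakil}, a {\it singularity type} is a class of germs
under the equivalence relation generated by smooth morphisms.

\begin{thm}\label{murphy}
The singularity type of any point of a scheme of finite type over
$\Qb$ occurs on some $\Sp_g^r$. The parity of $r$ can be prescribed.
\end{thm}

\begin{rem}
Results of this kind originate in Mn\"ev's theorem on configurations
of points and lines \cite{mnev}, which uses von Staudt's geometric
addition and multiplication; for schemes see \cite{lv}. Vakil
\cite{vakil} deduced from it that many moduli spaces have all
singularity types. Section 3 is an adaptation of the method of von
Staudt and Mn\"ev to involutions of $\P^1$, proved here from the
beginning because we cannot allow free parameters. Theorem
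\ref{murphy} is deduced from one of Vakil's results.

The theta characteristics of a double cover that we use are well
known, as is their vanishing: see \cite{hfarkas}, \cite{fay},
\cite{accola}, \cite{beauville}. Converse statements, in which
vanishing implies the existence of an involution, go back to Farkas
and Accola. What we need, and prove in section 2, is that these theta
constants generate the full ideal of the locus of double covers, and
that others generate the ideals of linear equivalences among the
branch points.

Our results are local on $\V_g(\Sigma)$ and $\Sp_g^r$: these loci may
have further components, about which we say nothing. The genus
produced by the proofs is very large.
\end{rem}

In the following, tensor products of line bundles are written as
products. A {\it test ring} is a local Artin $\C$-algebra with residue
field $\C$.

\section{Theta constants of double covers}
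Let $\Def(C)$ be the germ of the universal deformation of a curve $C$.
It is smooth with cotangent space $H^0(K_C^2)$, and it is the germ of
$\M_g^{4,8}$ at any point over $C$. The {\it Wronskian} of two
sections of a line bundle $L$ is
$W(s,t):=s\,dt-t\,ds\in H^0(K_CL^2)$.

A theta characteristic $\ka$ on $C$ extends uniquely over $\Def(C)$.
Its cohomology is computed, after any base change, by a skew-symmetric
matrix $N_\ka$ of size $h^0(\ka)$, whose entries vanish at the origin
\cite{mumtheta}, \cite{harris}. In terms of the corresponding basis
$s_i$ of $H^0(\ka)$, the differential of the $(i,j)$ entry at the
origin is $W(s_i,s_j)$, up to a non-zero constant \cite{nagaraj}. If
$h^0(\ka)=r+1$, the entries of $N_\ka$ are the local equations of
$\Sp_g^r$.

For a family of line bundles of degree $g-1$, the determinant of a
matrix computing the cohomology is an equation of the pullback of the
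theta divisor. So for even $\ka=\ka_m$ the theta constant is a unit
times $\det N_\ka$, and the local equation of $\cD_m$ is the Pfaffian
$p_\ka:=\operatorname{Pf}N_\ka$.

\begin{lm}\label{wronski}
Let $B$ be a curve of genus $h\ge2$ and $L$ a line bundle of degree
$2h+2$ on it. The Wronskians of the pencils $H^0(M)$, for the
non-special square roots $M$ of $L$, span $H^0(K_BL)$.
\end{lm}
\begin{proof}
For a square root $M$ let $\Theta_M\subset\Pic^1(B)$ be the pullback
of the theta divisor under $A\mapsto MA^{-2}$. By (T1) these $4^h$
divisors are given by a basis of sections of a line bundle $\cL$
algebraically equivalent to $4\Theta$. We restrict them to
$B\subset\Pic^1(B)$. If $M$ is special, so is every $M(-2x)$, and the
restriction is zero. If $M$ is not special, the cohomology of
$M(-2x)$ is computed by $H^0(M)\to M|_{2x}$, so $\Theta_M$ cuts out
the divisor of the Wronskian.

It remains to see that $H^0(\cL)\to H^0(\cL|_B)$ is onto. The system
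$|\cL|_B|$ has dimension $3h$. So does the set of quadruples of
non-special effective divisors of degree $h$ whose sum lies in it, so
a general member is such a sum. Each of the four divisors is cut on
$B$ by a translate of the theta divisor. The sum of these translates
is algebraically equivalent to $\cL$ and has the same restriction to
$B$, and therefore belongs to $|\cL|$.
\end{proof}

Now let $\iota$ be an involution of $C$ with $2n$ fixed points, and
assume that the quotient $\pi:C\to B$ has genus $h\ge2$. Denote by
$\Delta\subset B$ the branch divisor, and write
$\pi_*\cO_C=\cO_B\oplus\de^{-1}$, so that $\de^2=\cO(\Delta)$ and
$K_C=\pi^*(K_B\de)$. The fixed locus $\Def(C)^\iota$ is smooth, and is
the deformation space of $(B,\Delta)$. Its conormal space is the
anti-invariant part of $H^0(K_C^2)$. This part is
$w\cdot\pi^*H^0(K_B^2\de)$, where $w$ is the equation of the
ramification divisor.

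For a subset $S\subset\Delta$ with reduced preimage $\widetilde S$,
and a line bundle $M$ with $M^2=K_B\de(-S)$, the bundle
$\ka(S,M):=\pi^*M(\widetilde S)$ is a theta characteristic. Since
$\pi_*\cO(\widetilde S)=\cO\oplus\de^{-1}(S)$, we have
\begin{equation}\label{push}
\pi_*\ka(S,M)=M\oplus K_BM^{-1}.
\end{equation}
The bundle $M$ extends uniquely over $\Def(C)^\iota$, and
(\ref{push}) holds in this family.

\begin{prop}\label{force}
If $\iota$ has at least eight fixed points, the ideal of
$\Def(C)^\iota$ in $\Def(C)$ is generated by some of the $p_\ka$.
\end{prop}
\begin{proof}
Take $|S|=n-4$, so that $\deg M=h+1$. By (\ref{push}), for
$\ka=\ka(S,M)$ we have $h^0(\ka)=2+2h^1(M)$. Thus $\ka$ is even, and
$p_\ka$ vanishes on $\Def(C)^\iota$. We show that the differentials of
these functions span the conormal space.

If $M$ is not special, the sections of $\ka$ come from the pencil
$H^0(M)$, and $dp_\ka$ is their Wronskian. Its divisor is the sum of
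the ramification divisor, of $\pi^*S$, and of the pullback of the
divisor of the Wronskian of $H^0(M)$. By lemma \ref{wronski}, for a
fixed $S$ these differentials span the subspace $H^0(K_B^2\de(-S))$ of
$H^0(K_B^2\de)$.

Choose $T\subset\Delta$ with $n-3$ points. As $K_B^2\de(-T)$ has
degree $4h-1$, these points impose independent conditions on
$H^0(K_B^2\de)$. Hence this space is the sum of the above subspaces
for $S\subset T$.
\end{proof}

\begin{prop}\label{linear}
Let $S\subset\Delta$ satisfy $\cO(S)\cong\de$, and let $\xi$ be the
section of the relative Jacobian of $B$ over $\Def(C)^\iota$ given by
$\de(-S)$. The ideal of the zero scheme of $\xi$ is generated by the
restrictions of some of the $p_\ka$.
\end{prop}
\begin{proof}
At the origin $K_B\de(-S)=K_B$, so we may take for $M$ the theta
characteristic of $B$ labeled by an odd $m$. Then $\ka=\ka(S,M)$ is
even, by (\ref{push}). Write $\xi$ as a map to $\C^h$ vanishing at the
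origin. The extension of $M$ differs from the extension of the theta
characteristic by $\xi/2$. Taking determinants of cohomology in
(\ref{push}), we get on $\Def(C)^\iota$
$$
p_\ka^2=\text{unit}\cdot\theta_m(\tau_B,\xi/2)\,\theta_m(\tau_B,-\xi/2).
$$
This germ is smooth, so $p_\ka$ is a unit times
$\theta_m(\tau_B,\xi/2)$. By (T2), near $z=0$ the odd theta functions
generate the ideal $(z_1,\dots,z_h)$.
\end{proof}

\section{Points in involution}
Let $U$ be a scheme of finite type over $\Qb$ and $y\in U(\Qb)$. We
freely replace $U$ by \'etale neighborhoods of $y$. For a test ring
$R$, an {\it $R$-point} means an $R$-point of $U$ lifting $y$. The
{\it value} of an object over $U$ is its value at $y$, and a function
is {\it irrational} if its value is not in $\Q$.

A {\it configuration} consists of a finite set $P$ of sections of
$\P^1_U$ with distinct values, containing the constants $1,2,3$, and
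of involutions $\s_1,\dots,\s_k$ of $\P^1_U$. A {\it pair} of $\s_i$
is a two-element subset $\{x,\s_ix\}$ of $P$, and we require each
$\s_i$ to have at least two pairs. A {\it realization} over $R$ is a
lift to $\P^1(R)$ of the values of $P$, with $1,2,3$ lifted to
themselves, such that for each $i$ one involution of $\P^1_R$
exchanges the two points of every lifted pair of $\s_i$. Each
$R$-point gives a realization. The configuration is {\it complete} if
this is a bijection for all $R$.

An involution is determined by two pairs. Therefore a complete
configuration stays complete if we adjoin to $P$ a section $\s_ix$,
where $x\in P$, whose value is new.

\begin{lm}\label{rational}
Every finite subset of $\P^1(\Q)$ is contained in a configuration of
constant points and involutions, all defined over $\Q$, that has only
the constant realization. We may assume that it contains $\infty$ and
the involutions $q-t$ for $q=0,\dots,19$.
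\end{lm}
\begin{proof}
Start with the points $1,\dots,12$ and the involutions $12/t$ and
$q-t$ for $7\le q\le19$. Let $t\mapsto t+\e v(t)$ be a realization over
$\C[\e]/\e^2$. A deformation of $q-t$ has the graph
$t+t'=q+\e(\alpha+\beta tt')$. So on its pairs $v(t)+v(t')$ is an
affine function of $tt'$. All cubic polynomials $v$ have this
property. For $q=7,8,9$ it gives three linear equations for
$v(1),\dots,v(7)$, with coefficients
$$
(1,-3,2,2,-3,1,0),\quad(3,-8,5,0,5,-8,3),\quad(0,1,-3,2,2,-3,1).
$$
They are independent, so $v$ agrees with a cubic on $1,\dots,7$. Any
six consecutive integers form three pairs, so $v$ agrees with the same
cubic on $1,\dots,12$.

In the same way, on the pairs $\{1,12\},\{2,6\},\{3,4\}$ the quantity
$t'v(t)+tv(t')$ must be an affine function of $t+t'$. This holds for
quadratic $v$, but for $v=t^3$ the quantity is $12((t+t')^2-24)$.
Hence $v$ is quadratic. It vanishes at $1,2,3$, so it is zero. Thus
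the scheme of realizations is a reduced point.

We now adjoin $0,-1,\dots,-5$ by means of $7-t$, and $\infty$ by means
of $12/t$. The involutions $q-t$ for $0\le q\le6$ then have two pairs
each and can be added. With $-t$ and $1-t$ we adjoin any interval of
integers. Finally, a non-integral fraction $a/b$ is the image of $2b$
under $2a/t$, which has the pairs $\{0,\infty\}$ and $\{1,2a\}$.
\end{proof}

\begin{lm}\label{equations}
Let $a_1,\dots,a_l$, with $l\ge1$, be irrational functions. Near $y$
they can be extended to a list of irrational functions
$a_1,\dots,a_N$ satisfying a finite system of equations of the forms
\begin{equation}\label{atomic}
z_i+z_j=q,\qquad z_iz_j=q,\qquad z_iz_j=z_{j'}\qquad(q\in\Q),
\end{equation}
so that the functions in any one equation have distinct values, and
the $R$-points correspond bijectively to the solutions in $R$ that
lift the values.
\end{lm}
\begin{proof}
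We may assume that $U$ is affine, obtained from a finitely generated
algebra $A$ over a number field. A number field is \'etale over $\Q$,
so the $R$-points are the ring homomorphisms $A\to R$ lifting $y$.
Extend the given functions to generators of the $\Q$-algebra $A$.
Adding rational multiples of $a_1$, we make the new generators
irrational. Write $A=\Q[X_1,\dots,X_n]/(F_1,\dots,F_s)$, and let
$\Lambda$ be the local ring of $\Q[X_1,\dots,X_n]$ at $y$.

Let $\Gamma$ be the set of irrational elements of $\Lambda$ that can
be obtained from the $X_i$ by the following operations:
\begin{itemize}
\item $a\mapsto q-a$;
\item $a\mapsto q/a$, if $q\ne0$ and $a(y)^2\ne q$;
\item $(a,b)\mapsto ab$, if $a(y)\ne b(y)$ and $ab$ is irrational.
\end{itemize}
We claim that $\Gamma$ contains every irrational polynomial.

Since $q/a=-(-q/a)$, the set $\Gamma$ is stable under
${\rm PGL}(2,\Q)$. Since $ab=\frac12(2a)b$, it contains every
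irrational product of two of its elements. It also contains every
irrational sum $a+b$ of two of its elements: for $e=0$ or $e=1$ the
quotient $(b+e)/a$ is irrational, and
$$
a+b=a\bigl(1+(b+e)/a\bigr)-e.
$$
Next let $c_1+\dots+c_j$ be any irrational sum of elements of
$\Gamma$. For a general $q\in\Q$ all the partial sums of
$qX_1+c_1+\dots+c_j-qX_1$ are irrational, so this sum is in $\Gamma$.
Finally, the $\Q$-span of $\Gamma$ contains $1$ and the $X_i$. It is a
ring, because for $a,b\in\Gamma$ one of $ab$ and $a(b+1)$ is
irrational. This proves the claim.

Choose a sequence of operations that produces $-X_1$ and all the
$X_1+F_j$. We take an unknown for each $X_i$, and an unknown and an
equation for each operation. We add the equations saying that the
unknowns for $-X_1$ and for $X_1+F_j$ have sum zero. This system is as
required.
\end{proof}

\begin{prop}\label{staudt}
Let $a_1,\dots,a_l$, with $l\ge1$, be irrational functions with
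distinct values, and let $Q\subset\Qb\setminus\Q$ be a finite set not
containing these values. There is a complete configuration such that:
\begin{enumerate}
\item $P$ contains $\infty$ and the $a_i$, and no value of $P$ is in
$Q$;
\item every element of $P$ is an irrational function or a constant in
$\P^1(\Q)$;
\item every $\s_i$ is either constant and defined over $\Q$, or has a
value that is not defined over $\Q$;
\item the involutions $q-t$ for $q=0,\dots,19$ are among the $\s_i$.
\end{enumerate}
\end{prop}
\begin{proof}
Take the system of lemma \ref{equations}. Each of its equations says
that three pairs, formed by six points with distinct values, belong to
one involution. For the first two forms in (\ref{atomic}) these are
$\{z_i,z_j\}$ and two rational pairs of $q-t$ or $q/t$. For the third
they are $\{z_i,z_j\}$, $\{z_{j'},1\}$ and $\{0,\infty\}$, and the
value of the involution $a_{j'}/t$ is not defined over $\Q$.

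Different unknowns may have equal values, so we move the points apart.
Choose an integer $m_i$ for each unknown, with $m_i=0$ for $i\le l$,
and an integer $n_e$ for each equation $e$. Put in $P$ the functions
$a_i+m_i$. For each $e$ put in $P$ the images of its six points under
$t\mapsto n_e-t$, and take the conjugate of its involution by this
map. For each unknown $z_i$ in $e$ take also the involution
$n_e+m_i-t$, together with two of its rational pairs. It exchanges
$a_i+m_i$ and $n_e-a_i$. For a general choice of the integers, the
irrational functions in $P$ have distinct values outside $Q$. Lastly,
add the configuration of lemma \ref{rational} for all the rational
constants used.

In any realization the rational constants do not move. Write the lift
of $a_i+m_i$ as $z_i+m_i$. The lift of $n_e-a_i$ is then $n_e-z_i$, and
the involution attached to $e$ imposes the equation $e$. So the
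realization comes from a unique $R$-point.
\end{proof}

\section{Recovering $Y$ from theta constants}
An involution of $\P^1$ can be expressed through linear equivalences,
since it is induced by a translation of order two on an elliptic curve
covering $\P^1$. Such elliptic curves depend on two parameters, which
we will fix by the following lemma. The origin of an elliptic double
cover of $\P^1$ is always a ramification point.

\begin{lm}\label{elliptic}
Let $R$ be a test ring, and let $a,b,c\in R$ be such that $a$, $b$,
$a\pm b$ and $\mu:=(a^2+b^2)/2$ are units. Suppose that the double
cover
$$
E:\quad w^2=t^4-2ct^2+a^2b^2
$$
is smooth over $R$ and unramified over $t=a$. Let $q\in E(R)$ lie over
$t=a$, and let $\eta$ be the point of order two whose translation
induces $t\mapsto-t$. Then $4q=\eta$ if and only if
$2c=\mu+a^2b^2/\mu$.
\end{lm}
\begin{proof}
The translations by $E[2]$ induce the maps $\pm t$ and $\pm ab/t$. The
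quotient by this group is $(t^2+a^2b^2/t^2)/2$. This function
therefore equals $x\circ[2]$ for an even function $x$ of degree two on
$E$. The values of $x$ at $0$, at $\eta$ and at the other two points
of order two are $c$, $\infty$ and $\pm ab$. So translation by $\eta$
induces the involution
$$
(x-c)(x'-c)=c^2-a^2b^2.
$$
We have $x(2q)=\mu$, and $x$ is \'etale at $2q$. Hence
$2q+\eta=-2q$ if and only if $\mu$ is fixed by this involution, that
is, $(\mu-c)^2=c^2-a^2b^2$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
We start with $U=Y$, and pass to \'etale neighborhoods of $y$ whenever
needed. Let $B_0$ be the fiber of $\cB$ at $y$.

\smallskip
{\it The given curve.} A general pencil in $|3K_{B_0}|$ gives a simply
branched map $f:B_0\to\P^1$ over $\Qb$, unramified over $\infty$.
Denote its ramification points by $\rho_j$, and put $b_j=f(\rho_j)$.
Fix $m\gg0$. For each $j$ take a general function
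$u_j\in H^0(m f^*\infty)$ subject to $du_j(\rho_i)=0$ for all $i\ne j$.
This linear system has no base points, and it separates points outside
the ramification. So $du_j(\rho_j)\ne0$, the divisors
$D_j\in|f^*\cO(m)|$ of the $u_j$ are reduced, and $f$ takes distinct
finite values at all the points of all the $D_j$, different from the
$b_i$. Adding an algebraic number to $f$, we make these values and the
$b_i$ irrational.

The line bundles involved are non-special, so $f$ and the $u_j$ extend
over $U$. We may assume that the points of the $D_j$ and the branch
points extend to sections. Apply proposition \ref{staudt} to the
functions obtained by evaluating $f$ at the points of the $D_j$, with
$Q=\{b_j\}$. We get a complete configuration $P,\s_1,\dots,\s_k$, with
$k\ge20$.

\smallskip
{\it The elliptic curves.} Choose coordinates $t_i$ on $\P^1_U$ in
which $\s_i$ is $t_i\mapsto-t_i$. Let $F$ be a number field over which
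the values of $P$ and of the $t_i$, and the $b_j$, are defined. For
$i=1,\dots,k$ in turn we choose integers $n_i,n_i'$, and put
$$
\alpha_i=t_i(n_i),\qquad\beta_i=t_i(n_i'),\qquad
\mu_i=(\alpha_i^2+\beta_i^2)/2.
$$
We require the four points $n_i,\s_in_i,n_i',\s_in_i'$ to have
distinct values, not met so far and not in $Q$. If $\s_i$ is not a
rational constant involution, we also require $\s_in_i$ and $\s_in_i'$
to be irrational functions. By property (3) each choice excludes only
finitely many integers. By Hilbert's irreducibility theorem
\cite[Chapter 9]{lang}, applied to the choice of $n_i'$, we may further
require that
\begin{equation}\label{nonsquare}
\sqrt{\mu_i(y)}\notin F\left(\sqrt{\mu_1(y)},\dots,
\sqrt{\mu_{i-1}(y)}\right).
\end{equation}
Let $E_i\to\P^1_U$ be the double cover
$$
w^2=(t_i^2-\mu_i)(t_i^2-\alpha_i^2\beta_i^2/\mu_i).
$$

Using $-t$ and $1-t$, adjoin to $P$ a long interval of integers
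containing all the $n_i,n_i'$, and then adjoin the $\s_in_i$ and
$\s_in_i'$. By property (2), a rational constant is either already in
$P$ or has a new value. So the configuration remains complete. We
choose the interval so that $|P|=2p$ is even, with
$p\ge\max(6,\,m\deg f)$. All values of $P$ lie in $\P^1(F)$. By
(\ref{nonsquare}), at $y$ the set $P$ and the branch loci of
$f,E_1,\dots,E_k$ are pairwise disjoint.

\smallskip
{\it The relations.} Let $\phi$ be one of the maps $f$ or
$E_i\to\P^1$. By a {\it relation} we mean a reduced divisor
$D\subset\phi^{-1}(P)$ such that $\cO(D)\cong\phi^*\cO(e)$ for some
$e$. On $E_i$ this means an even number of points with sum zero. We
use the following relations.
\begin{itemize}
\item[(a)] The divisors $D_j$.
\item[(b)] Let $\eta\in E_i[2]$ induce $\s_i$. Number the pairs of
$\s_i$ so that the first contains neither $n_i$ nor $n_i'$. Choose
points $q_l$ and $q_l'=q_l+\eta$ over the two points of the $l$-th
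pair. For $l>1$ take the two relations
$$
(q_1'-q_1)\pm(q_l'-q_l)=0.
$$
\item[(c)] The same two relations for the point $\eta'\in E_i[2]$ that
induces $\alpha_i\beta_i/t_i$, and for the two pairs with
$t_i$-coordinates $\{\alpha_i,\beta_i\}$ and
$\{-\alpha_i,-\beta_i\}$.
\item[(d)] For a point $q$ over $n_i$, the relation
$$
q+(q+\eta)+(q+\eta')+(q+\eta+\eta')+q_1'-q_1=0.
$$
It says that $4q=\eta$, and holds by lemma \ref{elliptic}.
\end{itemize}
In (b)--(d) a term $-q_l$ stands for the other point in the fiber of
$q_l$. The four or six points of each relation lie in distinct fibers.

Let $\cH$ be the smooth germ parametrizing the positions of the points
of $P$ and of all the branch points, near their values, with $1,2,3$
fixed. The covers, and the points of the relations, extend uniquely
over $\cH$. Let $Z\subset\cH$ be the subscheme on which all the bundles
$\phi^*\cO(e)(-D)$ from (a)--(d) remain trivial. Our construction gives
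a morphism of formal germs $(U,y)\to Z$. We claim that it is an
isomorphism.

Consider a point of $Z$ with values in a test ring. By (b), the
difference $q_l'-q_l$ is independent of $l$ and has order two.
Translation by it descends to an involution of $\P^1$ that exchanges
all the lifted pairs of $\s_i$. So the positions of the points of $P$
form a realization. By completeness we get a morphism $Z\to(U,y)$,
which is a left inverse of the one above. To prove the claim it is
enough to show that this left inverse is a closed immersion, that is,
that a tangent vector to $Z$ which does not move $P$ is zero.

For such a vector, (b) and (c) show that the deformed branch divisor of
$E_i$ is invariant under $-t_i$ and $\alpha_i\beta_i/t_i$. So the
deformed curve has the form of lemma \ref{elliptic}. By (d) and that
lemma, its branch points do not move.

Now let $\dot b_i$ be the velocities of the $b_i$. Outside the
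ramification points the map $f$ trivializes the deformation of $B_0$,
and $D_j$ does not move. By (a) the function $u_j$ deforms, with the
same divisor, to $u_j(1+\e\psi)$, where $\psi$ is regular outside the
$\rho_i$. Near $\rho_i$ write $f=b_i+z^2$. A coordinate on the deformed
curve is $z-\e\dot b_i/2z$, and so
$$
u_j\psi=-\frac{\dot b_i}{2z}\,\frac{du_j}{dz}+\text{regular}.
$$
By the choice of $u_j$, the only possible pole of $\psi$ is a simple
one at $\rho_j$, and it is present if $\dot b_j\ne0$. As $B_0$ is not
rational, $\dot b_j=0$. The claim is proved.

\smallskip
{\it The curve $C$.} Let $\widetilde B_0\to\P^1$ be the Galois closure
of $f$, and let $H\to\P^1$ be the double cover branched at $P$. Taking
all fibers at $y$ and all products over $\P^1$, put
$$
B:=\widetilde B_0\times E_1\times\dots\times E_k,\qquad C:=B\times H.
$$
The branch loci of the factors are disjoint. So $C$ is smooth and
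connected, and is a Galois cover of $\P^1$ whose group $G$ is the
product of the groups of the factors. The group $G$ is generated by
its inertia subgroups, which have order two. The central subgroup
$(\Z/2)^{k+1}$ acts on the fixed points of each inertia involution, so
there are at least $2^k\ge8$ of them. The quotient by such an
involution covers $B_0$ or $H$, so it has genus at least two. By
proposition \ref{force} the ideal of $\Def(C)^G=\cH$ in $\Def(C)$ is
generated by some of the $p_\ka$.

The double cover $C\to B$ is branched at the preimage $\Delta$ of $P$,
and its bundle $\de$ is the pullback of $\cO(p)$. Let $D$ be one of our
relations. Then $e\le p$, and $D$ lies over at most $p$ points of $P$.
Let $S\subset\Delta$ be the union of the preimage of $D$ and of the
fibers over $p-e$ other points of $P$. Over $\cH$ the bundle $\de(-S)$
is the pullback of $\phi^*\cO(e)(-D)$. Pullback of Jacobians has finite
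reduced kernel, so these two sections have the same zero scheme in the
germ $\cH$. By proposition \ref{linear} the ideal of $Z$ in $\cH$ is
therefore generated by some more of the $p_\ka$.

Choose a level structure on $C$, and let $\Sigma$ be the set of labels
of all the theta characteristics used. We have shown that $Z$ is the
germ of $\V_g(\Sigma)$ at $C$.

\smallskip
Covers of a fixed type, with a level structure, are parametrized by a
stack that is \'etale over the space of their branch points. So, after
a last \'etale extension, $C$ extends to a family with level structure
over $U$, and this family covers $\cB\times_YU$. The classifying map
$U\to\M_g^{4,8}$ identifies the formal germ of $U$ at $y$ with that of
$\V_g(\Sigma)$. Hence near $y$ it factors through $\V_g(\Sigma)$, and
is \'etale over it.
\end{proof}

\begin{proof}[Proof of corollaries \ref{belyi} and \ref{germs}]
For a curve over $\Qb$ apply the theorem to $Y=\operatorname{Spec}\Qb$.
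Conversely, an isolated point of $\V_g(\Sigma)$ is defined over $\Qb$,
and so is any curve that it covers \cite{gd}. For corollary
\ref{germs} take a constant family $\cB$, and note that \'etale
neighborhoods of the points of $Y(\Qb)$ cover $Y$.
\end{proof}

\section{From all theta characteristics to one}
Let $C$ be a non-hyperelliptic curve of genus $g\ge4$, and let
$\nu:X\to C$ be the unramified cover with group $H_1(C,\Z/2)$. All
theta characteristics of $C$ pull back to the same theta
characteristic $L$ of $X$, and $\nu_*L=\bigoplus_\ka\ka$. For a general
$C$ a basis of $H^0(L)$ consists of the square roots of the
differentials given by the gradients of the odd theta functions. We
first prove an analog of lemma \ref{wronski} for Prym varieties.

\begin{lm}\label{prym}
Let $\eta$ be a line bundle of order two on $C$. The Wronskians
$W(s,t)$, for $s\in H^0(\ka)$, $t\in H^0(\ka\eta)$ and all theta
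characteristics $\ka$, span $H^0(K_C^2\eta)$.
\end{lm}
\begin{proof}
The Wronskians are computed on the double cover
$\pi:\widetilde C\to C$ defined by $\eta$, where they are
anti-invariant under the involution $x\mapsto x'$. We recall some facts
from \cite{mumprym}. The line bundles on $\widetilde C$ with norm $K_C$
and even $h^0$ form a translate $P^+$ of the Prym variety. The theta
divisor of $\widetilde C$ cuts on it $2\Xi$, where $\Xi$ is a principal
polarization. The theta characteristics in $P^+$ are the $4^{g-1}$
bundles $\tilde\ka=\pi^*\ka$ such that $\ka$ and $\ka\eta$ have the
same parity. The map $x\mapsto\cO(x-x')$ embeds $\widetilde C$ in the
non-identity component $P'$ of the kernel of the norm.

Choose a point of order two as the origin of $P'$. The pullbacks of
$\Xi$ under the maps $A\mapsto\tilde\ka A^2$ are then the divisors of
the functions $\theta_m(2z)$ of the Prym variety. Here $m$ has the
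parity of $\ka$. Indeed, for general $C$ the $2^{g-2}(2^{g-1}+1)$ points
$\tilde\ka$ with $\ka$ even are not on $\Xi$, so they account for all
even $m$, and parity is constant in families.

By \cite{clv}, if $C$ is not hyperelliptic, then
$H^1(P',\mathcal I_{\widetilde C}\otimes\cL)=0$ for every line bundle
$\cL$ algebraically equivalent to $n\Xi$ with $n\ge3$. By (T1) the
restrictions of the $\theta_m(2z)$ therefore span all sections of a
line bundle of degree $8g-8$ on $\widetilde C$. The map $z\mapsto-z$
induces the free involution $x\mapsto x'$, and by Riemann--Roch on $C$
both of its eigenspaces have dimension $3g-3$. So the restrictions of
the odd functions span a space of dimension $3g-3$.

Let $\ka$ be odd. If $h^0(\tilde\ka)>2$, then $\tilde\ka(2x-2x')$ has
sections for all $x$, and the restriction is zero. Otherwise
$H^0(\tilde\ka)$ has a basis $s,t$ as in the statement. Locally in $x$
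the cohomology of $\tilde\ka(2x-2x')$ is computed by a map
$$
\begin{pmatrix}0&\partial\\ {\rm ev}&*\end{pmatrix}:\
H^0(\tilde\ka)\oplus\tilde\ka(2x)|_{2x}\longrightarrow
H^1(\tilde\ka)\oplus\tilde\ka|_{2x'},
$$
where $\partial$ is Serre dual to evaluation on $2x$. Its determinant
is $W(s,t)(x)\,W(s,t)(x')$. It follows that the restriction of
$\theta_m(2z)$ has the same divisor as $W(s,t)$. So these Wronskians
span a space of dimension $3g-3=h^0(K_C^2\eta)$.
\end{proof}

\begin{prop}\label{cover}
Let $g'$ be the genus of $X$, and let $r+1=h^0(L)$. The germ of
$\Sp_{g'}^r$ in $\Def(X)$ lies in the subgerm $\Def(C)$, and is
defined there by the entries of the matrices $N_\ka$ for all theta
characteristics $\ka$ of $C$.
\end{prop}
\begin{proof}
The covering group acts on $\Def(X)$ with fixed locus $\Def(C)$, and
preserves the germ of $\Sp_{g'}^r$. By lemma \ref{prym} the Wronskians
of sections of $L$ span every non-invariant summand of
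$H^0(K_X^2)=\bigoplus_\eta H^0(K_C^2\eta)$. So the group acts trivially
on the tangent space of this germ. Being finite, it acts trivially on
the germ itself, which is thus contained in $\Def(C)$. Over $\Def(C)$
the cohomology of $L$ is computed by $\bigoplus_\ka N_\ka$.
\end{proof}

\begin{proof}[Proof of theorem \ref{single}]
Take $U\to\V_g(\Sigma)$ from the proof of theorem \ref{main}. The
scheme $U$ is reduced. Replace it by a non-empty open subset on which
all the $h^0(\ka_m)$ are constant. Each curve $C$ of the family has a
faithful action of $(\Z/2)^4$, so it is not hyperelliptic.

All the $N_\ka$ vanish on the germ of $U$ at $C$, which is the germ of
$\V_g(\Sigma)$. Conversely, the Pfaffians defining $\V_g(\Sigma)$ lie
in the ideal generated by the entries of the $N_\ka$. So this ideal
defines the germ of $U$. After an \'etale extension the pairs $(X,L)$
form a family over $U$, and by proposition \ref{cover} the map
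$U\to\Sp_{g'}^r$ is \'etale.
\end{proof}

\section{Singularities of $\Sp_g^r$}
The last proof does not apply at a singular point of $Y$, where theta
constants outside $\Sigma$ could vanish. We use a different cover, for
which all the cohomology is under control.

\begin{proof}[Proof of theorem \ref{murphy}]
By \cite[Main Theorem 1.1]{vakil}, the given singularity type occurs on
a Hilbert scheme at a smooth curve $B\subset\P^n$. The curves
constructed there, by means of \cite{fp}, are sections of a smooth
projectively normal surface by hypersurfaces of arbitrarily large
degree. So we may assume that $B$ is linearly normal, and that both
$A_1:=\cO_B(1)$ and $A_2:=K_BA_1^{-1}$ are very ample. Let $\mathcal W$
be the subscheme of the smooth germ $\Def(B,A_1)$ on which all sections
of $A_1$ extend. The Hilbert scheme is smooth over $\mathcal W$, so
$\mathcal W$ has the given singularity type.

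Take a line bundle $M$ of large degree, and put $\de_i=MA_i^{-1}$, so
that $M^2=K_B\de_1\de_2$. Choose $u_i\in H^0(\de_i^2)$ with reduced and
disjoint divisors $\Delta_i$. In the total space of $\de_1\oplus\de_2$
consider the curves
\begin{equation}\label{quadruple}
w_1^2=u_1+a_1w_2,\qquad w_2^2=u_2+a_2w_1,
\end{equation}
where $a_1\in H^0(\de_1^2\de_2^{-1})$ and
$a_2\in H^0(\de_2^2\de_1^{-1})$. Let $\pi:X\to B$ be the one with
$a_1=a_2=0$. Let $\cN$ be the smooth germ parametrizing the
deformations of $(B,\Delta_1,\Delta_2)$ together with $a_1,a_2$. The
square roots $\de_i$ and $M$ extend over $\cN$, and hence so do the
$A_i$. As $A_1^4=K_B^2(\Delta_2-\Delta_1)$ and $\Delta_1$ has large
degree, the map $\cN\to\Def(B,A_1)$ is smooth. On the family
(\ref{quadruple}) the bundle $L:=\pi^*M$ is a theta characteristic, and
the basis $1,w_1,w_2,w_1w_2$ gives
\begin{equation}\label{push2}
\pi_*L=M\oplus A_1\oplus A_2\oplus K_BM^{-1}.
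\end{equation}
Put $r+1=h^0(X,L)$. Its parity changes with that of $\deg M$.

\smallskip
We first check that $\cN\to\Def(X)$ is an embedding. The map is
equivariant for $(\Z/2)^2$, and the three kinds of parameters belong to
different characters. The deformations of $(B,\Delta_1,\Delta_2)$ are
exactly the invariant ones. A non-zero $a_i$ cannot vanish on all of
$\Delta_i$, so to first order it moves the image of some ramification
point. Since $H^0(\pi^*T_B)=0$, it then deforms $X$ non-trivially.

\smallskip
Next we show that the germ of $\Sp^r_g$ at $(X,L)$, where $g$ is the
genus of $X$, lies in $\cN$. The sections in $H^0(M)\subset H^0(L)$
extend over $\cN$. In a suitable basis the corresponding rows of $N_L$
therefore vanish on $\cN$. The differentials of their entries span the
space $V$ generated by the $W(s,t)$, for $s\in H^0(M)$ and
$t\in H^0(L)$. These entries generate the ideal of $\cN$ provided that
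$V$ has codimension at most $\dim\cN$ in
\begin{multline*}
H^0(K_X^2)=H^0(K_B^2\de_1^2\de_2^2)\oplus w_2H^0(K_B^2\de_1^2\de_2)\\
\oplus w_1H^0(K_B^2\de_1\de_2^2)\oplus w_1w_2H^0(K_B^2\de_1\de_2).
\end{multline*}
The first summand has the dimension of $\Def(B,\Delta_1,\Delta_2)$. The
last lies in $V$, because the Wronskians of sections of a bundle $M$ of
large degree span $H^0(K_BM^2)$ \cite{bel}. For the second, take
$s\in H^0(M)$ and $t\in H^0(A_1)$. Then
$$
W(s,w_1t)=w_2\left(u_1(s\,dt-t\,ds)+\tfrac12\,st\,du_1\right).
$$
The sections of $A_1$ generate its bundle of $1$-jets $J^1A_1$. So for
$M$ of large degree the map
$H^0(M)\otimes H^0(A_1)\to H^0(M\otimes J^1A_1)$ is onto. The tensors
with product zero thus give all of $w_2u_1H^0(K_BMA_1)$, which consists
of the sections of the second summand that vanish on $\Delta_1$. The
products $st$ span $H^0(MA_1)=H^0(K_B\de_2)$, and $du_1$ has no zeros on
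$\Delta_1$. Hence the codimension of $V$ in the second summand is at
most
$$
h^1\bigl(K_B\de_2(-\Delta_1)\bigr)=h^0(\de_1^2\de_2^{-1}).
$$
By symmetry the third contributes at most $h^0(\de_2^2\de_1^{-1})$. The
total is at most $\dim\cN$, as required.

\smallskip
It remains to find the equations of $\Sp_g^r$ inside $\cN$. In
(\ref{push2}) the bundle $M$ has no $H^1$, the bundle $K_BM^{-1}$ has
no $H^0$, and the cohomology of $A_2$ is dual to that of $A_1$. So the
entries of $N_L$ generate on $\cN$ the ideal of the preimage of
$\mathcal W$. The germ of $\Sp_g^r$ at $(X,L)$ is therefore smooth over
$\mathcal W$.
\end{proof}

\begin{thebibliography}{GSM04}
\bibitem[Ac75]{accola}{{\it R. Accola,} Riemann surfaces, theta
functions, and abelian automorphisms groups, Lecture Notes in Math.
483, Springer, 1975.}
\bibitem[Bea13]{beauville}{{\it A. Beauville,} Vanishing thetanulls on
curves with involutions, Rend. Circ. Mat. Palermo {\bf 62} (2013),
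61--66.}
\bibitem[Bel79]{belyi}{{\it G. Belyi,} Galois extensions of a maximal
cyclotomic field, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 43} (1979),
267--276.}
\bibitem[Ben15]{benzo}{{\it L. Benzo,} Components of moduli spaces of
spin curves with the expected codimension, Math. Ann. {\bf 363}
(2015), 385--392.}
\bibitem[BEL91]{bel}{{\it A. Bertram, L. Ein, R. Lazarsfeld,}
Surjectivity of Gaussian maps for line bundles of large degree on
curves, Lecture Notes in Math. 1479, Springer, 1991, 15--25.}
\bibitem[CS03]{cs}{{\it L. Caporaso, E. Sernesi,} Characterizing curves
by their odd theta-characteristics, J. Reine Angew. Math. {\bf 562}
(2003), 101--135.}
\bibitem[CLV08]{clv}{{\it S. Casalaina-Martin, M. Lahoz, F. Viviani,}
Cohomological support loci for Abel--Prym curves, Matematiche
(Catania) {\bf 63} (2008), 205--222.}
\bibitem[FP96]{fp}{{\it B. Fantechi, R. Pardini,} On the Hilbert scheme
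of curves in higher-dimensional projective space, Manuscripta Math.
{\bf 90} (1996), 1--15.}
\bibitem[FaG05]{gfarkas}{{\it G. Farkas,} Gaussian maps,
Gieseker--Petri loci and large theta-characteristics, J. Reine Angew.
Math. {\bf 581} (2005), 151--173.}
\bibitem[FaH67]{hfarkas}{{\it H. Farkas,} Automorphisms of compact
Riemann surfaces and the vanishing of theta constants, Bull. Amer.
Math. Soc. {\bf 73} (1967), 231--232.}
\bibitem[Fay73]{fay}{{\it J. Fay,} Theta functions on Riemann surfaces,
Lecture Notes in Math. 352, Springer, 1973.}
\bibitem[GD06]{gd}{{\it G. Gonz\'alez-Diez,} Variations on Belyi's
theorem, Q. J. Math. {\bf 57} (2006), 339--354.}
\bibitem[GSM04]{gsm}{{\it S. Grushevsky, R. Salvati Manni,} Gradients
of odd theta functions, J. Reine Angew. Math. {\bf 573} (2004),
45--59.}
\bibitem[Ha82]{harris}{{\it J. Harris,} Theta-characteristics on
algebraic curves, Trans. Amer. Math. Soc. {\bf 271} (1982), 611--638.}
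\bibitem[Ig72]{igusa}{{\it J.-I. Igusa,} Theta functions, Grundlehren
Math. Wiss. 194, Springer, 1972.}
\bibitem[La83]{lang}{{\it S. Lang,} Fundamentals of Diophantine
geometry, Springer, 1983.}
\bibitem[LV13]{lv}{{\it S. H. Lee, R. Vakil,} Mn\"ev--Sturmfels
universality for schemes, A celebration of algebraic geometry, Clay
Math. Proc. 18, Amer. Math. Soc., 2013; arXiv:1202.3934.}
\bibitem[Mn88]{mnev}{{\it N. Mn\"ev,} The universality theorems on the
classification problem of configuration varieties and convex polytopes
varieties, Lecture Notes in Math. 1346, Springer, 1988, 527--543.}
\bibitem[Mu71]{mumtheta}{{\it D. Mumford,} Theta characteristics of an
algebraic curve, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 4} (1971),
181--192.}
\bibitem[Mu74]{mumprym}{{\it D. Mumford,} Prym varieties I,
Contributions to analysis, Academic Press, 1974, 325--350.}
\bibitem[Mu84]{tata}{{\it D. Mumford,} Tata lectures on theta II,
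Progr. Math. 43, Birkh\"auser, 1984.}
\bibitem[Na90]{nagaraj}{{\it D. S. Nagaraj,} On the moduli of curves
with theta-characteristics, Compositio Math. {\bf 75} (1990),
287--297.}
\bibitem[Po94]{poor}{{\it C. Poor,} The hyperelliptic locus, Duke
Math. J. {\bf 76} (1994), 809--884.}
\bibitem[Sc02]{schneider}{{\it O. Schneider,} Vanishing thetanulls and
hyperelliptic curves, arXiv:math/0210196.}
\bibitem[Te87]{teixidor}{{\it M. Teixidor i Bigas,} Half-canonical
series on algebraic curves, Trans. Amer. Math. Soc. {\bf 302} (1987),
99--115.}
\bibitem[Va06]{vakil}{{\it R. Vakil,} Murphy's law in algebraic
geometry: badly-behaved deformation spaces, Invent. Math. {\bf 164}
(2006), 569--590.}
\end{thebibliography}
\end{document}
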